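\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ov}{\overline}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\alg}{alg}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{A Tarski theorem for pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Free pro-$p$ groups of different finite ranks have different first-order
theories. We show that these theories converge as the rank grows, and that the
limit is the theory of the free pro-$p$ group of countable rank. Its profinite
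models are exactly the locally free pro-$p$ groups that are not finitely
generated. The same theory is the limit for Demushkin groups of growing rank,
and the almost sure theory of a random pro-$p$ group. In particular, no
sentence expresses that a finitely generated pro-$p$ group is free.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Tarski asked whether first-order logic can distinguish non-abelian free groups
of different ranks. Sela \cite{S} and Kharlampovich and Myasnikov \cite{KM}
proved that it cannot. The common theory of these groups is also the theory of
the closed orientable surface groups of genus at least $2$, and it consists of
the sentences that hold almost surely in a random group of density less than
$1/2$ \cite{KMS}. The elementary subgroups of a finitely generated non-abelian
free group are its non-abelian free factors \cite{S,KM,P}.

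For profinite groups the known results point the other way. Myasnikov and
Remeslennikov \cite{MR} showed that elementarily equivalent finitely generated
(f.g.) pro-$p$ groups are isomorphic. Jarden and Lubotzky \cite{JL} proved that
every f.g.\ profinite group is \emph{quasi-axiomatizable}: any profinite group
elementarily equivalent to it is isomorphic to it. Nies, Segal and Tent
\cite{NST} found that a single sentence often suffices, and asked whether this
is so for the free pro-$p$ group $F_d$ of rank $d\geq2$. Segal \cite{Se} has
since obtained such sentences for some soluble quotients of $F_2$.

These results use the fact that the size of a f.g.\ profinite group is visible
to first-order logic. But the sentence saying that a pro-$p$ group needs $d$
generators becomes more complicated as $d$ grows. One may therefore ask what a
fixed sentence can say about all the groups $F_d$ at once. Can it say that they
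are free, or that $d$ is even? And which profinite groups share the theory of
the free pro-$p$ group $F_\omega$ of countably infinite rank? This is the form
that Tarski's problem takes for pro-$p$ groups, and we solve it here.

Throughout, subgroups are closed, homomorphisms are continuous, and generation
is topological; $\dd(G)$ is the least number of generators of $G$. As in
\cite{NST}, $L_{\mathrm{gp}}$ is the language of groups, and $L_p$ is its
expansion by the power maps $g\mapsto g^\lambda$ for $\lambda\in\mathbb{Z}_p$.
The \emph{depth} of a formula is its quantifier depth.

\subsection{The limit theory}

Call a pro-$p$ group \emph{$N$-free} if each subgroup generated by at most $N$
elements is a free pro-$p$ group, and \emph{locally free} if it is $N$-free for
every $N$.

\begin{theorem}\label{main}
For each $k$ there is a number $N=N(k)$, independent of $p$, with the following
property. If $G$ and $H$ are $N$-free pro-$p$ groups with $\dd(G)>N$ and
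$\dd(H)>N$, then $G$ and $H$ satisfy the same $L_p$-sentences of depth at most
$k$.
\end{theorem}

Write $T_p$ for the theory of $F_\omega$. Thus a sentence in $T_p$ holds in
$F_d$ for all large $d$, and any other sentence fails in $F_d$ for all large
$d$. The profinite models of $T_p$ can be described completely.

\begin{theorem}\label{class}
A profinite group is elementarily equivalent to $F_\omega$ in $L_{\mathrm{gp}}$
if and only if it is a locally free pro-$p$ group that is not finitely
generated.
\end{theorem}

\subsection{Groups that look free}

The pro-$p$ counterparts of surface groups are the Demushkin groups. They, and
most pro-$p$ groups with somewhat fewer relations than generators, are governed
by $T_p$.

\begin{theorem}\label{examples}
Let $\sigma$ be a sentence of $T_p$. Then $\sigma$ holds

\emph{(i)} in every Demushkin pro-$p$ group of sufficiently large rank;

\emph{(ii)} in the Galois group of the maximal $p$-extension of every finite
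extension of $\mathbb{Q}_p$ of sufficiently large degree;

\emph{(iii)} with probability tending to $1$ as $d\to\infty$, in the pro-$p$
group
\[
\gen{x_1,\ldots,x_d\,;\ w_1,\ldots,w_r},
\]
where $r=r(d)\leq d-2\sqrt d$ and the $w_j$ are independent Haar-random elements
of the Frattini subgroup $\Phi(F_d)$.
\end{theorem}

As $T_p$ is complete, (iii) is a zero-one law. These results set limits to
axiomatizability.

\begin{corollary}\label{neg}
\emph{(i)} No sentence holds in all the groups $F_d$ and in no other f.g.\
pro-$p$ group. Indeed, if $d\geq N(k)+3$ then $F_d$ satisfies the same sentences
of depth at most $k$ as some non-free $d$-generator one-relator pro-$p$ group.

\emph{(ii)} $F_\omega$ is not quasi-axiomatizable, even among countably based
pro-$p$ groups. It is elementarily equivalent to a Sylow pro-$p$ subgroup of
$\mathrm{Gal}(\ov{\mathbb{Q}}_p/\mathbb{Q}_p)$, which has cohomological
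dimension $2$.
\end{corollary}

\subsection{Algebraic extensions}

Let $K$ be a f.g.\ subgroup of a pro-$p$ group $G$. An \emph{algebraic
extension} of $K$ in $G$ is a free pro-$p$ subgroup $X\geq K$ of finite rank
such that $K$ lies in no proper free factor of $X$. For abstract free groups
this notion is developed in \cite{KaM,MVW}, where a theorem of Takahasi \cite{T}
shows that $K$ has only finitely many algebraic extensions. The bound there
depends on the lengths of the generators of $K$. Our main tool is a bound that
does not depend on $K$ at all.

\begin{theorem}\label{bound}
Let $m\geq1$, let $G$ be an $(m!+m)$-free pro-$p$ group, and let $K\leq G$
satisfy $\dd(K)\leq m$. Then the algebraic extensions of $K$ in $G$ of rank at
most $m$ generate a subgroup $\cl_m(K)$ of rank at most $m!$, and this subgroup
is algebraic over $K$.
\end{theorem}

The proof takes place in the completed group algebra. That algebraic extensions
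of subgroups correspond to algebraic extensions of one-sided ideals is known for
abstract free groups, by work of Umirbaev \cite{U} and of Seidel, Ernst-West and
Puder \cite[Theorem 7.5]{SEP}. The saturated ideals of \S\ref{secbound} play the
part of the $L^2$-closed subgroups of Jaikin-Zapirain \cite{J}, and the
background on ranks of ideals goes back to Cohn \cite{C}. None of the machinery
of \cite{S,KM} is used.

Algebraic extensions also determine the elementary subgroups.

\begin{theorem}\label{elem}
Let $G$ be a locally free pro-$p$ group that is not finitely generated. A
subgroup $H$ is an elementary subgroup of $G$ if and only if $H$ is not finitely
generated and contains every algebraic extension in $G$ of each of its f.g.\
subgroups.
\end{theorem}

This applies to every retract of infinite rank. Corollary \ref{retract} is the
version for finite rank: any given formula is preserved by the inclusion
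$F_d\leq F_e$ once $e\geq d$ and $d$ is large.

The `only if' parts of Theorems \ref{class} and \ref{elem} rest on an explicit
formula that defines every maximal $n$-generator subgroup. It follows that all
f.g.\ subgroups of $F_d$ are definable (Corollary \ref{alldef}). By contrast,
the proper definable subgroups of an abstract free group are cyclic \cite{KM2}.

\subsection{Some problems}

We do not settle Problem 3 of \cite{NST}, which concerns a \emph{fixed} rank
$d$. Corollary \ref{neg}(i) shows only that the depth of a sentence axiomatizing
$F_d$ would have to tend to infinity with $d$. Our argument needs a supply of
new generators, and in $F_d$ the supply runs out.

\medskip\noindent\textbf{Problem 1.} Given $d\geq2$ and $k$, does some proper
quotient of $F_d$ satisfy the same sentences of depth at most $k$ as $F_d$?

\medskip\noindent\textbf{Problem 2.} Does Theorem \ref{examples}(iii) hold
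throughout the Golod--Shafarevich range $r\leq(\frac14-\varepsilon)d^2$?

\subsection{Organization of the paper}

Section \ref{secalg} translates algebraic extensions into the language of
modules, and Section \ref{secbound} proves Theorem \ref{bound}. Theorem
\ref{main} is deduced in Section \ref{secbf} by a back-and-forth argument.
Section \ref{secdef} treats definability and proves Theorems \ref{class} and
\ref{elem}. Theorem \ref{examples} and Corollary \ref{neg} are established in
Section \ref{secex}.

\section{Algebraic extensions and bound modules}\label{secalg}

\subsection{Some preliminaries}

For the standard facts recalled here see \cite{RZ}, \cite{NSW} and \cite{B}.
The closed subgroup generated by $Y$ is written $\gen Y$. An \emph{$n$-generator}
group is one with $\dd(G)\leq n$.

Subgroups of free pro-$p$ groups are free, and a pro-$p$ group $G$ is free if
and only if $H_2(G,\Fp)=0$. In a free pro-$p$ group $E$ of finite rank, any
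elements that are linearly independent modulo $\Phi(E)$ form part of a basis. A
\emph{free factor} is a subgroup generated by part of a basis. Thus $A\leq E$ is
a free factor if and only if $A/\Phi(A)\to E/\Phi(E)$ is injective.

The closure of a directed union of $n$-generator subgroups of a profinite group
is again an $n$-generator group, as one sees in the finite quotients. By Zorn's
Lemma, every $n$-generator subgroup therefore lies in a maximal $n$-generator
subgroup. The same holds for submodules of a profinite module.

For the rest of this section, $E$ is free pro-$p$ on $x_1,\ldots,x_d$. The ring
$\Lambda=\Fp[[E]]$ consists of the power series in the non-commuting variables
$\xi_j=x_j-1$. It is local, with maximal ideal
\begin{equation}\label{aug}
\m=\bigoplus_j\Lambda\xi_j=\bigoplus_j\xi_j\Lambda .
\end{equation}
Modules are profinite left modules. The free ones are the products of copies of
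$\Lambda$, and every closed submodule of a free module is free. A f.g.\ free
module $P$ has rank $\rk P=\dim P/\m P$.

For $K\leq E$, let $I_K$ be the closed left ideal generated by $K-1$. As
$\Lambda$ is free over $\Fp[[K]]$ on either side, $I_K$ is induced from the
augmentation ideal of $\Fp[[K]]$. Hence
\begin{equation}\label{IK}
I_K/\m I_K\cong K/\Phi(K),\qquad \Lambda/I_K\cong\Fp[[E/K]].
\end{equation}
In particular, $g\in K$ if and only if $g-1\in I_K$.

Following \cite{C}, call a f.g.\ module $M$ \emph{bound} if
$\Hom_\Lambda(M,\Lambda)=0$. Quotients of bound modules are bound, and a bound
module has no non-zero map to a free module. A f.g.\ module that is not bound
maps onto $\Lambda$, because left ideals are free.

\subsection{From modules to free factors}

\begin{lemma}\label{crit}
If $E$ is algebraic over its f.g.\ subgroup $K$, then $\m/I_K$ is bound.
\end{lemma}

\begin{proof}
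Among the direct summands of $\m$ that contain $I_K$, let $P$ have least rank.
Then $\m/P$ is free. Also $P/I_K$ is bound, since the kernel of an epimorphism
$P\to\Lambda$ killing $I_K$ would be a smaller summand. It suffices to show that
$P=\m$.

Put $W=\Lambda/P$ and $w=1+P$. Let $E$ act diagonally on the completed tensor
product $W\widehat\otimes W$ over $\Fp$, and define
\[
\Delta:\Lambda\to W\widehat\otimes W,\qquad \lambda\mapsto\lambda(w\otimes w).
\]
As $K$ fixes $w$, the map $\Delta$ kills $I_K$. It sends $P$ into the kernel $Z$
of the augmentation $W\widehat\otimes W\to\Fp$. Now $Z$ has the submodule
$(\m/P)\widehat\otimes W$, with quotient $\m/P$. Both are free, because the
diagonal action on $\Lambda\widehat\otimes W$ is untwisted by
$g\otimes y\mapsto g\otimes g^{-1}y$. Since $P/I_K$ is bound, we conclude that
$\Delta(P)=0$.

The Pontryagin dual of $\Lambda$ is the algebra of locally constant functions
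$E\to\Fp$. Let $B$ be the annihilator of $P$ in this algebra; it is the dual of
$W$. It contains the constants, as $P\subseteq\m$. If $f,f'\in B$ then $ff'$
corresponds to the functional $(f\otimes f')\circ\Delta$, which kills $P$. So
$B$ is a subalgebra.

Write $g\sim h$ if $f(g)=f(h)$ for all $f\in B$. The algebra $B$ contains the
characteristic function $1-(f-c)^{p-1}$ of each level set of each $f\in B$. By
compactness, $B$ therefore consists of all the locally constant functions that
are constant on $\sim$-classes. Now $g\sim h$ means that $g-h\in P$, that is,
$gA=hA$ where $A$ is the stabilizer of $w$ in $E$. Thus $B$ is also the
annihilator of $I_A$, and so $P=I_A$.

As $P$ is a direct summand of $\m$, the map $P/\m P\to\m/\m^2$ is injective. By
(\ref{IK}) this is the map $A/\Phi(A)\to E/\Phi(E)$. So $A$ is a free factor of
$E$ containing $K$. Hence $A=E$ and $P=\m$.
\end{proof}

\begin{lemma}\label{factor}
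Let $K\leq X\leq E$, where $X$ is algebraic over $K$. Then $I_X/I_K$ is bound,
and every free factor of $E$ that contains $K$ contains $X$.
\end{lemma}

\begin{proof}
By Lemma \ref{crit}, $I_X/I_K$ is induced from a bound $\Fp[[X]]$-module. It is
bound because $\Lambda$ is a product of copies of $\Fp[[X]]$. If $A\geq K$ is a
free factor then $\m/I_A$ is free, so the natural map $I_X/I_K\to\m/I_A$ is
zero. Thus $X\leq A$.
\end{proof}

Let $K\leq E$ be finitely generated. A free factor of least rank containing $K$
is algebraic over $K$. By Lemma \ref{factor} it is both the smallest free factor
of $E$ containing $K$ and the largest algebraic extension of $K$ in $E$. We
denote it by $\alg_E(K)$. In particular, if $E$ is generated by algebraic
extensions of $K$ then $E$ is algebraic over $K$.

\section{Bounding the rank}\label{secbound}

Keep the notation $E,\Lambda,\m$. In this section, \emph{ideal} means a f.g.\
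left ideal of $\Lambda$ contained in $\m$.

\begin{lemma}\label{ideals}
Let $P$ and $Q$ be ideals. Then $P\cap Q$ is an ideal, and

\emph{(i)} $\rk(P+Q)+\rk(P\cap Q)=\rk P+\rk Q$;

\emph{(ii)} $\m P\cap\m Q=\m(P\cap Q)$;

\emph{(iii)} if $Q\subsetneq P$ and $P/Q$ is bound, then $Q\cap\m P\neq\m Q$.
\end{lemma}

\begin{proof}
The sequence $0\to P\cap Q\to P\oplus Q\to P+Q\to0$ splits, since $P+Q$ is free.
This gives the first claim and (i). By (\ref{aug}), each $t\in\m$ is uniquely of
the form $\sum\xi_jt_j$, and $t\in\m P$ if and only if every $t_j$ lies in $P$.
This gives (ii). If $Q\cap\m P=\m Q$ then a basis of $Q$ extends to a basis of
$P$, so $P/Q$ is free. This gives (iii).
\end{proof}

Call an ideal $T$ \emph{saturated} if $\rk Q>\rk T$ for every ideal
$Q\supsetneq T$. Given an ideal $P$, choose a maximal one among the ideals of
least rank that contain $P$. It is saturated; we call it a \emph{saturation} of
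$P$.

\begin{proposition}\label{sum}
Let $T$ be a saturated ideal of rank $r$, and let $e\geq0$. Suppose that
$P_1,\ldots,P_n$ are ideals containing $T$, such that $P_i/T$ is bound and
$\rk P_i\leq r+e$ for each $i$. Then $P_1+\cdots+P_n$ lies in an ideal of rank
at most $(e+1)!\,r$.
\end{proposition}

\begin{proof}
We use induction on $e$. Discard those $P_i$ that equal $T$. If none remain, as
happens when $e=0$, there is nothing to prove.

For any ideal $Q\supseteq T$, Lemma \ref{ideals}(i) and the saturation of $T$
give
\begin{equation}\label{step}
\rk(Q+P_i)=\rk Q+\rk P_i-\rk(Q\cap P_i)\leq\rk Q+e,
\end{equation}
and the inequality is strict if $Q\cap P_i\neq T$.

By Lemma \ref{ideals}(iii) there are elements
$t_i\in(T\cap\m P_i)\smallsetminus\m T$. Renumber so that $t_1,\ldots,t_s$ span
the same subspace of $T/\m T$ as $t_1,\ldots,t_n$, with $s\leq r$. Let $T'$ be a
saturation of $T+P_1+\cdots+P_s$. By (\ref{step}),
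\[
\rk T'\leq r+se\leq(e+1)r.
\]

Now $\m T'$ contains $\m T$ and $t_1,\ldots,t_s$, so it contains every $t_i$. By
Lemma \ref{ideals}(ii), $t_i\in\m(T'\cap P_i)$. As $t_i\notin\m T$, it follows
that $T'\cap P_i\neq T$. Hence
\[
\rk(T'+P_i)\leq\rk T'+e-1\qquad\text{for all }i.
\]
Moreover $(T'+P_i)/T'$ is bound, being a quotient of $P_i/T$. By induction, all
the ideals $T'+P_i$ lie in one ideal of rank at most $e!\rk T'\leq(e+1)!\,r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
We may assume that $K\neq1$. Let $X_1,\ldots,X_n$ be algebraic extensions of $K$
of rank at most $m$, and put $E=\gen{X_1,\ldots,X_n}$. We show by induction on
$n$ that $\dd(E)\leq m!$. The inductive hypothesis gives $\dd(E)\leq m!+m$, so
$E$ is free and we may work in $\Lambda=\Fp[[E]]$.

Let $T$ be a saturation of $I_K$, and put $r=\rk T$; thus $1\leq r\leq m$. Set
$P_i=T+I_{X_i}$. The ideal $T\cap I_{X_i}$ contains $I_K$, so its rank is at
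least $r$. Hence $\rk P_i\leq\rk I_{X_i}\leq m$. Also $P_i/T$ is a quotient of
$I_{X_i}/I_K$, which is bound by Lemma \ref{factor}. Since $\sum P_i=\m$,
Proposition \ref{sum} gives
\[
\dd(E)=\rk\m\leq(m-r+1)!\,r\leq m!.
\]

The group $\cl_m(K)$ is the closure of the directed union of these groups $E$.
So it is generated by $m!$ elements, and is therefore free. It is algebraic over
$K$ because it is generated by algebraic extensions of $K$.
\end{proof}

\section{Back and forth}\label{secbf}

Let $G$ and $H$ be $(m!+m)$-free pro-$p$ groups, and let $\ov g$, $\ov h$ be
tuples in $G$, $H$ of the same length, at most $m$. Put
$\cl_m(\ov g)=\cl_m(\gen{\ov g})$. We write
\[
(G,\ov g)\sim_m(H,\ov h)
\]
if some isomorphism $\cl_m(\ov g)\to\cl_m(\ov h)$ sends $\ov g$ to $\ov h$.

Whether $X$ is algebraic over $K$ depends only on the pair $K\leq X$. This has
the following consequence.

\begin{itemize}
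\item[(R)] Let $\theta$ be an isomorphism from a subgroup of $G$ containing
$\cl_m(\ov g)$ onto a subgroup of $H$ containing $\cl_m(\ov h)$, with
$\theta(\ov g)=\ov h$. Then $\theta$ maps $\cl_m(\ov g)$ onto $\cl_m(\ov h)$.
\end{itemize}

\begin{lemma}\label{split}
Let $K$ be a f.g.\ subgroup of a free pro-$p$ group $D$ of finite rank, and put
$A=\alg_D(K)$. Let $\ov b$ be a tuple in $D$ that is linearly independent modulo
$A\Phi(D)$. Then $\gen{A,\ov b}$ is a free factor of $D$. If moreover
$D=\gen{C,\ov b}$ with $C\leq A$, then $C=A$, and $\ov b$ together with a basis
of $C$ is a basis of $D$.
\end{lemma}

\begin{proof}
A basis of $A$ together with $\ov b$ is independent modulo $\Phi(D)$. This gives
the first claim. For the second, the retraction $D\to A$ that kills $\ov b$ maps
$\gen{C,\ov b}$ onto $C$.
\end{proof}

\begin{proposition}\label{extend}
For each $m\geq1$ there exists $M=M(m)\geq m$ such that the following holds. Let
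$G$ and $H$ be $(M!+M)$-free, with $\dd(H)>M!+M$. Suppose that
$(G,\ov g)\sim_M(H,\ov h)$, where $\ov g$ has length less than $m$. Then for
each $g\in G$ there exists $h\in H$ with
\[
(G,\ov g,g)\sim_m(H,\ov h,h).
\]
\end{proposition}

\begin{proof}
Define
\[
e_0=m!,\qquad n_i=e_i+m,\qquad e_{i+1}=e_i+n_i!\qquad(0\leq i\leq m!),
\]
and let $M=e_{m!+1}$. All these numbers are at most $M$. Put $K=\gen{\ov g}$ and
$K'=\gen{\ov h}$, and let $\theta:\cl_M(K)\to\cl_M(K')$ be the given
isomorphism.

\medskip\noindent\textbf{Step 1.} \emph{Splitting off the part of $g$ that is
free over $K$.} Set
\[
E_0=\cl_m(\ov g,g),\qquad C_i=\cl_{n_i}(K),\qquad E_{i+1}=\gen{E_i,C_i}.
\]
By Theorem \ref{bound}, $\dd(E_i)\leq e_i$, so each $E_i$ is free. Put
$A_i=\alg_{E_i}(K)$ and $s_i=\dim E_i/A_i\Phi(E_i)$. As $A_i$ has rank at most
$n_i$, and $C_i$ is algebraic over $K$, we have
\[
A_i\leq C_i\leq A_{i+1}.
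\]
Extend a basis of $A_i$ to a basis of $E_i$ by a tuple $\ov b$, of length $s_i$.
Then $E_{i+1}=\gen{C_i,\ov b}$, so $\ov b$ spans $E_{i+1}/A_{i+1}\Phi(E_{i+1})$.
Hence $s_{i+1}\leq s_i$.

Since $s_0\leq m!$, there is an $i\leq m!$ with $s_{i+1}=s_i$. Fix this $i$ and
the corresponding $\ov b$. Then $\ov b$ is independent modulo
$A_{i+1}\Phi(E_{i+1})$. By Lemma \ref{split}, $\ov b$ together with a basis of
$C_i$ is a basis of $E_{i+1}$.

\medskip\noindent\textbf{Step 2.} \emph{The choice of $h$.} Put
$A'=\theta(A_i)$ and $C'=\theta(C_i)$. Both are algebraic over $K'$, and
$C'=\cl_{n_i}(K')$ by (R). The space $H/\cl_M(K')\Phi(H)$ has dimension greater
than $M\geq s_i$. So there is a tuple $\ov c$ in $H$, of length $s_i$, that is
independent modulo $\cl_M(K')\Phi(H)$. It has the following property:

\begin{itemize}
\item[$(*)$] if $\gen{K',\ov c}\leq D\leq H$ and $\dd(D)\leq M$, then $\ov c$ is
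independent modulo $\alg_D(K')\Phi(D)$.
\end{itemize}

\noindent Indeed, such a $D$ is free, $\alg_D(K')\leq\cl_M(K')$, and
$\Phi(D)\leq\Phi(H)$.

Let $E'=\gen{C',\ov c}$. Then $\dd(E')\leq\dd(E_{i+1})\leq M$ and
$C'\leq\alg_{E'}(K')$. By $(*)$ and Lemma \ref{split}, $\ov c$ together with a
basis of $C'$ is a basis of $E'$. So the restriction of $\theta$ to $C_i$
extends to an isomorphism $\psi:E_{i+1}\to E'$ with $\psi(\ov b)=\ov c$. Put
$h=\psi(g)$, and note that
\[
h\in\psi(E_i)=\gen{A',\ov c}.
\]

\medskip\noindent\textbf{Step 3.} \emph{$E'$ contains $\cl_m(\ov h,h)$.} Let $X$
be an algebraic extension of $\gen{\ov h,h}$ in $H$ of rank at most $m$. The
group $D=\gen{X,A',\ov c}$ satisfies $\dd(D)\leq m+e_i=n_i$. Therefore
\[
A'\leq\alg_D(K')\leq\cl_{n_i}(K')=C'.
\]
By $(*)$ and Lemma \ref{split}, $\gen{\alg_D(K'),\ov c}$ is a free factor of
$D$. It contains $\ov h$ and $h$, so it contains $X$ by Lemma \ref{factor}.
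Hence $X\leq\gen{C',\ov c}=E'$.

\medskip As $E_{i+1}$ contains $\cl_m(\ov g,g)$, the proposition follows by
applying (R) to $\psi$.
\end{proof}

Theorem \ref{main} is the case of empty tuples in the next result, since
$\cl_m(1)=1$.

\begin{theorem}\label{types}
For each $k\geq1$ there exists $m\geq k$ such that the following holds with
$N=m!+m$. Let $G$ and $H$ be $N$-free, with $\dd(G)>N$ and $\dd(H)>N$. If
$(G,\ov g)\sim_m(H,\ov h)$ and the tuples have length at most $k$, then $\ov g$
and $\ov h$ satisfy the same $L_p$-formulae of depth at most $k$.
\end{theorem}

\begin{proof}
Put $m_0=2k$, $m_{j+1}=M(m_j)$ and $m=m_k$. We show by induction on $j\leq k$
that tuples of length at most $2k-j$ that are related by $\sim_{m_j}$ satisfy
the same formulae of depth at most $j$.

Quantifier-free formulae are preserved by an isomorphism between subgroups that
contain the tuples. So it suffices to consider $\exists x.\varphi(\ov y,x)$,
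where $\varphi$ has depth at most $j$, and tuples of length less than $2k-j$
with $(G,\ov g)\sim_{m_{j+1}}(H,\ov h)$. If $G\models\varphi(\ov g,g)$, then
Proposition \ref{extend} provides $h$ with
$(G,\ov g,g)\sim_{m_j}(H,\ov h,h)$. By induction $H\models\varphi(\ov h,h)$. The
converse follows by symmetry.
\end{proof}

\begin{corollary}\label{retract}
With $N$ as above, let $H$ be a retract of an $N$-free group $G$, and suppose
that $\dd(H)>N$. Then a tuple in $H$ of length at most $k$ satisfies the same
formulae of depth at most $k$ in $H$ as in $G$.
\end{corollary}

\begin{proof}
Let $\pi:G\to H$ be a retraction, and let $X$ be an algebraic extension of
$\gen{\ov h}\leq H$ of rank at most $m$. The group $D=\gen{X,\pi(X)}$ is free,
and $\pi$ retracts it onto $\pi(X)$. So $\pi(X)$ is a free factor of $D$
containing $\ov h$, and $X\leq\pi(X)\leq H$ by Lemma \ref{factor}. Thus
$\cl_m(\ov h)$ is the same in $H$ as in $G$, and Theorem \ref{types} applies.
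\end{proof}

\section{Definable subgroups}\label{secdef}

Write $[x,y]=x^{-1}y^{-1}xy$ and $x^z=z^{-1}xz$. We use three facts from
\cite{NST} (Lemma 5.2, Proposition 5.3 and \S2 there).

\begin{itemize}
\item If $K=\gen{v_1,\ldots,v_n}$ is a pro-$p$ group, then its derived group is
$[v_1,K]\cdots[v_n,K]$.
\item For each $n$, one formula expresses in all pro-$p$ groups that a given
$n$-tuple generates the group.
\item In a f.g.\ profinite group $X$, the subgroup $X^q$ generated by the $q$th
powers is open, and definable without parameters.
\end{itemize}

\subsection{Maximal $n$-generator subgroups}

For $n\geq1$ put
\[
\gamma_n(\ov v,x)\equiv\forall z.\Bigl(zv_1=v_1z\to\exists y_1,\ldots,y_n.\
[x,x^z]=[v_1,y_1]\cdots[v_n,y_n]\Bigr).
\]
Let $\gamma_n(\ov v;G)$ denote the set of $x\in G$ that satisfy this formula. In
any profinite group it is closed, being an intersection of preimages of a
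compact set.

\begin{proposition}\label{define}
Let $G$ be $(2n+1)$-free, and let $K=\gen{v_1,\ldots,v_n}$ be a maximal
$n$-generator subgroup with $\dd(K)=n$. Then $\gamma_n(\ov v;G)=K$.
\end{proposition}

\begin{proof}
If $z$ commutes with $v_1$, then $\gen{v_1,z}$ is free and abelian, hence
procyclic. So $\gen{K,z}$ is an $n$-generator group and $z\in K$. It follows
from the first fact above that $K\subseteq\gamma_n(\ov v;G)$.

Suppose now that $x\in\gamma_n(\ov v;G)\smallsetminus K$. By maximality,
$E=\gen{K,x}$ is free on $v_1,\ldots,v_n,x$. For each $j$ put $z_j=v_1^{p^j}$,
and choose a solution $\ov y^{(j)}$ in $G$ of the equation
\begin{equation}\label{surf}
[x,x^z]=[v_1,y_1]\cdots[v_n,y_n]
\end{equation}
with $z=z_j$.

\medskip\noindent\textbf{Claim.} \emph{For some $j$, equation \emph{(\ref{surf})}
with $z=z_j$ has a solution in $E$.}

Let $\ov u$ be a cluster point of the sequence $\ov y^{(j)}$. As $z_j\to1$, we
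have $\prod[v_i,u_i]=1$. The group $D=\gen{K,\ov u}$ is free, so this relation
gives $\sum v_i\wedge u_i=0$ in the exterior square of $D/\Phi(D)$. Hence
$\chi\mapsto(\chi(v_i),\chi(u_i))_i$ embeds $\Hom(D,\Fp)$ as a totally isotropic
subspace of the symplectic space $\Fp^{2n}$. Thus $\dd(D)\leq n$, and so $\ov u$
lies in $K$.

Choose an open normal subgroup $W$ of $G$ with $W\cap E\leq\Phi(E)$. Then
$\ov y^{(j)}$ lies in $EW$ for some $j$. The group $D_1=\gen{E,\ov y^{(j)}}$ is
free. The natural map $E\to E/\Phi(E)$ extends to $EW$, and hence to $D_1$, so
$E$ is a free factor of $D_1$. Applying a retraction $D_1\to E$ to
$\ov y^{(j)}$ proves the claim.

\medskip So (\ref{surf}) holds with $y_1,\ldots,y_n\in E$ and $1\neq z\in K$. We
derive a contradiction. The matrices over $R=\Fp[[K]]$ of the form
\[
\begin{pmatrix}1&\alpha&\tau\\0&\kappa&\beta\\0&0&1\end{pmatrix}
\qquad(\kappa\in K,\ \ \alpha,\beta,\tau\in R)
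\]
constitute a pro-$p$ group. Map $E$ into it by
$v_i\mapsto\mathrm{diag}(1,v_i,1)$ and $x\mapsto1+e_{12}+e_{23}$, and regard the
entries as functions on $E$. Then $\kappa$ is a homomorphism, and
\[
\beta(gh)=\beta(g)+\kappa(g)\beta(h),\qquad
\tau(gh)=\tau(g)+\tau(h)+\alpha(g)\beta(h).
\]
The image of $x^z$ is $1+ze_{12}+z^{-1}e_{23}$. Therefore
\[
\beta([x,x^z])=0,\qquad\tau([x,x^z])=z^{-1}-z\neq0.
\]

On the other hand, $\beta([v_i,y_i])=v_i^{-1}\kappa(y_i)^{-1}(v_i-1)\beta(y_i)$.
Applying $\beta$ to (\ref{surf}) thus gives
\[
\sum_ik_i(v_i-1)\beta(y_i)=0
\]
for certain $k_i\in K$. The elements $k_i(v_i-1)$ are congruent to $v_i-1$
modulo the square of the augmentation ideal of $R$, so they are a basis of that
ideal as a right module. Hence $\beta(y_i)=0$ for all $i$. But on the subgroup
where $\beta$ vanishes, $\tau$ is a homomorphism to the additive group of $R$.
So $\tau$ vanishes on the right-hand side of (\ref{surf}), a contradiction.
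\end{proof}

\begin{corollary}\label{alldef}
Every f.g.\ subgroup of $F_d$ is definable with parameters.
\end{corollary}

\begin{proof}
Let $K$ have rank $n\geq1$. Choose an open normal subgroup $W$ with
$W\cap K\leq\Phi(K)$. Then $K$ is a free factor of $U=KW$. Every subgroup
between $K$ and $U$ maps onto $K/\Phi(K)$, and if it has $n$ generators it is
therefore generated by $K$. So $K$ is definable in $U$ by Proposition
\ref{define}. The open subgroup $U$ is a finite union of cosets of some $F_d^q$,
so it is definable too.
\end{proof}

Let $\delta_n(\ov v)$ be a formula saying that $\gamma_n(\ov v;\,\cdot\,)$ is a
subgroup which contains $\ov v$, is generated by $\ov v$, and is not generated
by fewer than $n$ elements. Here generation is expressed by the second fact
above. Thus for a pro-$p$ group $G$,
\[
G\models\delta_n(\ov v)\iff
\gamma_n(\ov v;G)=\gen{\ov v}\ \text{ and }\ \dd(\gen{\ov v})=n.
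\]

Suppose that $G$ is locally free and not finitely generated. A maximal
$n$-generator subgroup has rank exactly $n$, since otherwise any element of $G$
could be adjoined to it. By Proposition \ref{define}, each of its bases
satisfies $\delta_n$. Consequently
\begin{equation}\label{cover}
G\models\forall u_1,\ldots,u_n\,\exists\ov v.\Bigl(\delta_n(\ov v)\wedge
\bigwedge_i\gamma_n(\ov v,u_i)\Bigr).
\end{equation}

\subsection{The profinite models}

\begin{proof}[Proof of Theorem \ref{class}]
The `if' statement is immediate from Theorem \ref{main}.

Conversely, let $G$ be a profinite group elementarily equivalent to $F_\omega$,
and fix $n\geq1$. In $F_\omega$, each tuple $\ov v$ that satisfies $\delta_n$
defines a subgroup isomorphic to $F_n$. So for each sentence $\sigma$ true in
$F_n$, the group $F_\omega$ satisfies the sentence
\[
\forall\ov v.\bigl(\delta_n(\ov v)\to\sigma\text{ holds in }
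\gamma_n(\ov v;\,\cdot\,)\bigr).
\]
It also satisfies the sentence in (\ref{cover}). All these sentences then hold
in $G$. Hence any $n$ elements of $G$ lie in a closed subgroup
$\gamma_n(\ov v;G)$ that is elementarily equivalent to $F_n$. By the theorem of
Jarden and Lubotzky quoted in the introduction, this subgroup is isomorphic to
$F_n$. It follows that $G$ is a pro-$p$ group and is locally free.

Finally, in $F_\omega$ the element $[x_1,x_2]\cdots[x_{2n+1},x_{2n+2}]$ is not a
product of $n$ commutators, since its image in the exterior square of
$\Fp^{2n+2}$ has rank $2n+2$. So some product of $n+1$ commutators in $G$ is not
a product of $n$ commutators. Therefore $\dd(G)>n$.
\end{proof}

\subsection{Elementary subgroups}

\begin{proof}[Proof of Theorem \ref{elem}]
If $H$ satisfies the stated conditions, then $\cl_m(\ov h)$ is the same in $H$
as in $G$, for all $m$ and all $\ov h$ in $H$. So $H$ is elementary by Theorem
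\ref{types}.

Conversely, let $H$ be elementary. By Theorem \ref{class}, it is not finitely
generated. Let $X$ be an algebraic extension in $G$ of
$K=\gen{h_1,\ldots,h_\ell}\leq H$, where $K\neq1$. We must show that $X\leq H$.

Let $m$ be the least rank of a f.g.\ subgroup containing $X$, and let $Y\geq X$
be a maximal $m$-generator subgroup. A free factor of $Y$ containing $K$
contains $X$, so it has rank at least $m$ and equals $Y$. Thus $Y$ is algebraic
over $K$. Choose a basis $\ov u$ of $Y$; it satisfies $\delta_m$.

The $\ell$-tuples that lie in a proper free factor of $Y$ form a closed set,
namely the image of the compact space
$\mathrm{Aut}(Y)\times\gen{u_1,\ldots,u_{m-1}}^\ell$. So for some power $q$ of
$p$, no tuple congruent to $\ov h$ modulo $Y^q$ lies in a proper free factor.
Choose finite group words $w_i$ with $h_i\equiv w_i(\ov u)\pmod{Y^q}$.

Let $\varphi(\ov h,\ov y)$ be a formula saying that $\delta_m(\ov y)$ holds,
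that $Y_1=\gamma_m(\ov y;G)$ contains $\ov h$, and that
$h_i\equiv w_i(\ov y)\pmod{Y_1^q}$ for each $i$. Then
$G\models\varphi(\ov h,\ov u)$. Whenever $G\models\varphi(\ov h,\ov y)$, the
isomorphism $Y_1\to Y$ sending $\ov y$ to $\ov u$ shows that $Y_1$ is an
algebraic extension of $K$ of rank $m$.

By Theorem \ref{bound}, all these tuples $\ov y$ lie in one f.g.\ subgroup of
$G$, say with $n$ generators. By (\ref{cover}),
\[
G\models\exists\ov v.\Bigl(\delta_n(\ov v)\wedge\forall\ov y.
\bigl(\varphi(\ov h,\ov y)\to\bigwedge_i\gamma_n(\ov v,y_i)\bigr)\Bigr).
\]
As $H$ is elementary, we may take $\ov v$ in $H$. Then
$X\leq Y\leq\gamma_n(\ov v;G)=\gen{\ov v}\leq H$.
\end{proof}

\section{Some examples}\label{secex}

\subsection{A criterion for $n$-freeness}

For abstract groups, Arzhantseva and Olshanskii \cite{AO} showed that subgroups
with few generators of a generic finitely presented group are free. We need a
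statement of this kind for pro-$p$ groups.

For $w\in\Phi(F_d)$, define a $d\times d$ matrix $\rho(w)=(\rho^{ab})$ over
$\Fp$ by
\[
w-1\equiv\sum_{a,b}\rho^{ab}\xi_a\xi_b\pmod{\m^3}.
\]
The map $\rho$ is a homomorphism. Its image consists of the alternating matrices
if $p$ is odd, and of the symmetric matrices if $p=2$.

\begin{proposition}\label{nfree}
Let $G=\gen{x_1,\ldots,x_d\,;\ w_1,\ldots,w_r}$ be a pro-$p$ presentation with
each $w_j\in\Phi(F_d)$, and put $\rho_j=\rho(w_j)$. If every non-trivial linear
combination of $\rho_1,\ldots,\rho_r$ has rank greater than $r+n$, then $G$ is
$n$-free.
\end{proposition}

\begin{proof}
Let $\Omega=\Fp[[G]]$, with augmentation ideal $\n$. Write
$w_j-1=\sum_bJ_{jb}\xi_b$, so that
$J_{jb}\equiv\sum_a\rho_j^{ab}\xi_a$ modulo $\m^2$. The presentation gives the
usual exact sequence $\Omega^r\to\Omega^d\to\Omega\to\Fp\to0$.

Let $K\leq G$ with $\dd(K)\leq n$. Tensoring with the right $\Omega$-module
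$Q=\Fp[[K\backslash G]]$ gives a complex
\[
Q^r\xrightarrow{\ \partial_2\ }Q^d\xrightarrow{\ \partial_1\ }Q,\qquad
\partial_2(c)=\Bigl(\sum_jc_jJ_{jb}\Bigr)_b,\qquad
\partial_1(y)=\sum_ay_a\xi_a .
\]
Its middle homology is $H_1(K,\Fp)$, which has dimension at most $n$. Also
$H_2(K,\Fp)$ is a quotient of $\ker\partial_2$. So it suffices to show that
$\partial_2$ is injective.

Put $Q_i=Q\n^i/Q\n^{i+1}$, and $Q_{-1}=0$. There are induced maps
$\ov\partial_2:Q_i^r\to Q_{i+1}^d$ and $\ov\partial_1:Q_i^d\to Q_{i+1}$. As
$\bigcap Q\n^i=0$, the injectivity of $\partial_2$ follows from the statements

\begin{itemize}
\item[$(*_i)$] for each non-zero $c\in Q_i^r$, the entries of $\ov\partial_2c$
span a space of dimension greater than $r$.
\end{itemize}

\noindent We prove these by induction on $i\geq0$.

Let $Z$ be the kernel of $\ov\partial_1$ on $Q_i^d$, and let
$B=\ov\partial_2(Q_{i-1}^r)\subseteq Z$. Every element of $Z$ lifts to a cycle
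in $(Q\n^i)^d$, because $\partial_1$ maps $(Q\n^{i+1})^d$ onto $Q\n^{i+2}$.
Suppose that such a cycle is a boundary $\partial_2c$. If $i\geq1$, the
inductive hypothesis forces $c\in(Q\n^{i-1})^r$; so for every $i$ the image of
the cycle in $Z$ lies in $B$. Hence $Z/B$ is a subquotient of $H_1(K,\Fp)$, and
\[
\dim Z/B\leq n.
\]

Now let $0\neq c\in Q_i^r$, and let $W\subseteq Q_i$ be the span of its entries;
thus $\dim W\leq r$. The $b$th entry of $\ov\partial_2c$ is
$\ov\partial_1y^{(b)}$, where
\[
y^{(b)}=\Bigl(\sum_j\rho_j^{ab}c_j\Bigr)_a\in W^d .
\]
Let $Y$ be the span of $y^{(1)},\ldots,y^{(d)}$. A non-zero linear functional
$\lambda$ on $W$, applied to each coordinate, maps $Y$ onto the column space of
$\sum_j\lambda(c_j)\rho_j$. So $\dim Y>r+n$.

The entries of any element of $Y$ lie in $W$, so $Y\cap B=0$ by $(*_{i-1})$.
Therefore $\dim(Y\cap Z)\leq n$, and $\dim\ov\partial_1Y>r$. This is $(*_i)$.
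\end{proof}

\subsection{Galois groups and random groups}

\begin{proof}[Proof of Theorem \ref{examples}]
Let $\sigma$ have depth at most $k$, and put $N=N(k)$. By Theorem \ref{main},
$\sigma$ holds in every $N$-free group that needs more than $N$ generators.

(i) A Demushkin group of rank $d$ has one defining relator $w\in\Phi(F_d)$. Up
to sign, $\rho(w)$ is the matrix of the cup product, so it is non-singular
\cite[\S III.9]{NSW}. By Proposition \ref{nfree}, the group is $N$-free when
$d>N+1$.

(ii) For an extension of $\mathbb{Q}_p$ of degree $f$, the group in question is
either free of rank $f+1$ or Demushkin of rank $f+2$
\cite[Theorem 7.5.11]{NSW}.

(iii) The group needs $d$ generators. Put $t=d-r-N\geq2\sqrt d-N$. Each
non-trivial linear combination of the $\rho(w_j)$ is uniformly distributed on
the image of $\rho$. It kills a given $t$-dimensional subspace of $\Fp^d$ with
probability at most $p^{-t(d-t)-t(t-1)/2}$, and there are fewer than
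$4p^{t(d-t)}$ such subspaces. So the hypothesis of Proposition \ref{nfree}, with
$n=N$, fails with probability at most
\[
4p^{\,r-t(t-1)/2}.
\]
This tends to $0$, since $r\leq d$ and $t(t-1)/2\geq(2-o(1))d$. Outside this
exceptional set of presentations, $\sigma$ holds once $d>N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{neg}]
(i) The relator $w=\prod_{i\leq d/2}[x_{2i-1},x_{2i}]$ has
$\rk\rho(w)\geq d-1>N(k)+1$. So the group it defines is $N(k)$-free and needs
$d$ generators. It is not free, as $1\neq w\in\Phi(F_d)$. Now apply Theorem
\ref{main}.

(ii) Let $P$ be the Sylow subgroup; it is countably based. The absolute Galois
group of $\mathbb{Q}_p$ has cohomological $p$-dimension $2$, while that of an
extension of degree divisible by $p^\infty$ has cohomological $p$-dimension at
most $1$ \cite[Theorem 7.1.8]{NSW}. So $P$ has cohomological dimension $2$, and
its subgroups of infinite index are free.

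The fixed field of $P$ contains finite extensions $L$ of $\mathbb{Q}_p$ of
arbitrarily large degree. The index of $P$ in the absolute Galois group of $L$
is prime to $p$, so the restriction map $H^1(L,\Fp)\to H^1(P,\Fp)$ is injective.
As $\dim H^1(L,\Fp)>[L:\mathbb{Q}_p]$, the group $P$ is not finitely generated.
Its f.g.\ subgroups therefore have infinite index, so $P$ is locally free. The
result follows from Theorem \ref{class}.
\end{proof}

\begin{thebibliography}{MVW}

\bibitem[AO]{AO} G. N. Arzhantseva and A. Yu. Olshanskii, Generality of the
class of groups in which subgroups with a lesser number of generators are free,
\emph{Mat. Zametki} \textbf{59} (1996), 489--496.

\bibitem[B]{B} A. Brumer, Pseudocompact algebras, profinite groups and class
formations, \emph{J. Algebra} \textbf{4} (1966), 442--470.

\bibitem[C]{C} P. M. Cohn, \emph{Free ideal rings and localization in general
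rings}, Cambridge Univ. Press, 2006.

\bibitem[J]{J} A. Jaikin-Zapirain, Free groups are $L^2$-subgroup rigid,
arXiv:2403.09515.

\bibitem[JL]{JL} M. Jarden and A. Lubotzky, Elementary equivalence of profinite
groups, \emph{Bull. London Math. Soc.} \textbf{40} (2008), 887--896.

\bibitem[KaM]{KaM} I. Kapovich and A. Myasnikov, Stallings foldings and the
subgroup structure of free groups, arXiv:math/0202285.

\bibitem[KM]{KM} O. Kharlampovich and A. Myasnikov, Elementary theory of free
non-abelian groups, \emph{J. Algebra} \textbf{302} (2006), 451--552.

\bibitem[KM2]{KM2} O. Kharlampovich and A. Myasnikov, Definable sets in a
hyperbolic group, arXiv:1111.0577.

\bibitem[KMS]{KMS} O. Kharlampovich, A. Miasnikov and R. Sklinos, First-order
sentences in random groups III, arXiv:2507.19740.

\bibitem[MR]{MR} A. G. Myasnikov and V. N. Remeslennikov, Recursive $p$-adic
numbers and elementary theories of finitely generated pro-$p$-groups,
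\emph{Math. USSR Izv.} \textbf{30} (1988), 577--597.

\bibitem[MVW]{MVW} A. Miasnikov, E. Ventura and P. Weil, Algebraic extensions in
free groups, arXiv:math/0610880.

\bibitem[NST]{NST} A. Nies, D. Segal and K. Tent, Finite axiomatizability for
profinite groups, arXiv:1907.02262.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of
number fields}, 2nd ed., Springer, 2008.

\bibitem[P]{P} C. Perin, Elementary embeddings in torsion-free hyperbolic
groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{44} (2011), 631--681.

\bibitem[RZ]{RZ} L. Ribes and P. Zalesskii, \emph{Profinite groups}, 2nd ed.,
Springer, 2010.

\bibitem[S]{S} Z. Sela, Diophantine geometry over groups VI: the elementary
theory of a free group, \emph{Geom. Funct. Anal.} \textbf{16} (2006), 707--730.

\bibitem[Se]{Se} D. Segal, On some relatively free pro-$p$ groups,
arXiv:2505.04816.

\bibitem[SEP]{SEP} M. Seidel, D. Ernst-West and D. Puder, Primitivity testing in
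free group algebras via duality, arXiv:2502.12885.

\bibitem[T]{T} M. Takahasi, Note on chain conditions in free groups,
\emph{Osaka Math. J.} \textbf{3} (1951), 221--225.

\bibitem[U]{U} U. U. Umirbaev, On ranks of elements of free groups,
\emph{Fundam. Prikl. Mat.} \textbf{2} (1996), 313--315.

\end{thebibliography}

\end{document}
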